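\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\sI}{\mathscr I}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Bernoulli shifts and the Baum-Connes conjecture}
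\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every countable group $\Gamma$, the equivariant KK-class of a Bernoulli shift $A^{\otimes\Gamma}$ depends only on the KK-class of $A$ and the position of its unit. Hence the K-theory formula for full shifts holds without assuming the Baum-Connes conjecture, and the Bernoulli shift on $\cO_2$ measures exactly the failure of that conjecture. The same method proves the conjecture for all amenable actions of exact groups on separable C*-algebras. We also give a totally disconnected system with an invariant regular basis for which the K-theory formula is false.
\end{abstract}

\maketitle

\setlength{\parindent}{0pt} \setlength{\parskip}{0.3cm}

\section{Introduction}

Our subject is the role of the Baum-Connes conjecture in K-theory computations for crossed products. Let a countable group $\Gamma$ act on a totally disconnected space $\Omega$ with an invariant regular basis $\mathcal V$. This is an invariant family of non-empty compact open sets which is closed under non-empty intersections, generates the ring of compact open sets, and has no member that is a finite union of smaller members. Cuntz, Echterhoff and Li \cite{C-E-L} proved that the natural map
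\begin{equation}\label{CEL}
\bigoplus_{[V]\in\Gamma\backslash\mathcal V}K_*(C^*_r(\Gamma_V))\longrightarrow K_*(C_0(\Omega)\rtimes_r\Gamma)
\end{equation}
is bijective if $\Gamma$ satisfies the Baum-Connes conjecture with coefficients. The independent resolutions of Li and Norling \cite{L-N1,L-N2} were designed to carry this formula over to general systems. Its basic example is the full shift. That case was extended to wreath products by Li \cite{Li}, and to noncommutative Bernoulli shifts by Chakraborty, Echterhoff, Kranz and Nishikawa \cite{C-E-K-N}. (For algebraic K-theory, see \cite{Co-L}.) All these C*-algebraic proofs establish an equivalence for finite subgroups and then invoke the conjecture. But the conjecture with coefficients is false in general \cite{H-L-S}. Even where it holds, it does not determine the K-theory of full crossed products by groups with property (T).

For Bernoulli shifts, it turns out that no hypothesis is needed. Let $Z$ be any countable $\Gamma$-set. Our main result, Theorem~\ref{main}, says that a KK-equivalence between unital separable C*-algebras $A$ and $B$ which preserves the class of the unit gives a $KK^\Gamma$-equivalence between $A^{\otimes Z}$ and $B^{\otimes Z}$. In particular, \eqref{CEL} is bijective for full shifts over all countable groups, and so is its analogue for full crossed products. For general invariant regular bases, by contrast, \eqref{CEL} need not be surjective (Proposition~\ref{counter}).

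The main result also reverses the relation between Bernoulli shifts and the conjecture. For every $\Gamma$ and every separable $\Gamma$-C*-algebra $B$, we obtain a long exact sequence
\begin{equation}\label{LES}
\dots\to K_*^{\rm top}(\Gamma;B)\overset{\mu}{\longrightarrow}K_*(B\rtimes_r\Gamma)\to K_*\big((B\otimes\cO_2^{\otimes\Gamma})\rtimes_r\Gamma\big)\to K_{*-1}^{\rm top}(\Gamma;B)\to\dots
\end{equation}
in which $\mu$ is the assembly map (Corollary~\ref{BC}). So \emph{$\Gamma$ satisfies the Baum-Connes conjecture if and only if $\cO_2^{\otimes\Gamma}\rtimes_r\Gamma$ has trivial K-theory}.

This point of view leads to new cases of the conjecture. We prove it for every amenable action of an exact group on a separable C*-algebra (Theorem~\ref{amenable}). The closest earlier results we know are those of Higson and Kasparov \cite{H-K}, for a-T-menable groups, and of Tu \cite{Tu}, which covers actions whose amenability comes from the centre of the multiplier algebra. Amenable actions of non-amenable groups on simple C*-algebras, as in \cite{O-S,G-S}, are never of the latter kind. We also show that the conjecture with coefficients passes to $\Gamma$ from the stabilizers of the finite non-empty subsets of a $\Gamma$-set with an invariant mean. For amenable groups, this gives a short proof of the Higson-Kasparov theorem.

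The proofs rest on a Kasparov product of infinitely many copies of one cycle. We give the copy at $z\in Z$ a weight which tends to infinity with $z$. This makes the resolvent compact, and it disturbs equivariance only by compact operators. The idea of growing weights comes from the infinite-dimensional Bott-Dirac operators of \cite{H-K-T,H-K}. The estimate which gives equivariance is essentially the one Ozawa used for wreath products \cite[\S~15.3]{B-O}. For finite $Z$, the main result is known \cite{Iz,C-E-K-N}.

\section{Infinite tensor powers}

Throughout, $\Gamma$ is a countable group and $Z$ is a non-empty countable $\Gamma$-set. The letter $S$ denotes a finite subset of $Z$, and $\Gamma_S$ is its setwise stabilizer. The C*-algebras to which we apply KK-theory are separable, and Hilbert modules are countably generated. Tensor products are minimal and commutators are graded. We refer to \cite{Bl} for standard facts on KK-theory.

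\begin{definition}
A pointed C*-algebra $(A,p)$ is a C*-algebra with a non-zero projection $p$. Its tensor power $(A,p)^{\otimes Z}$ is the inductive limit of the $A^{\otimes S}$ along the maps $a\mapsto a\otimes p\otimes\dots\otimes p$, with $\Gamma$ permuting the factors. We define $u_A:\C\to(A,p)^{\otimes Z}$ by $1\mapsto p^{\otimes Z}$.
\end{definition}

We write $A^{\otimes Z}$ if $p=1$. A homomorphism $\phi:(A,p)\to(B,q)$ is pointed if $\phi(p)=q$. It then induces an equivariant homomorphism $\phi^{\otimes Z}$, and homotopies of pointed homomorphisms induce equivariant homotopies.

We use the following results of Meyer and Nest \cite[\S\S~2, 4, 5, 10]{M-N}.
\begin{itemize}
\item[(MN1)] $KK^\Gamma$ is a triangulated category with countable direct sums. Extensions with an equivariant completely positive contractive (c.p.c.) section give exact triangles.
\item[(MN2)] An inductive limit $D=\varinjlim D_n$ is the homotopy colimit of the $D_n$ if there are equivariant c.p.c.\ maps $D\to D_n$ which converge pointwise to $\id_D$.
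\item[(MN3)] Let $\sI$ be the localizing subcategory generated by the algebras induced from finite subgroups. Up to isomorphism, there is a unique exact triangle $P\to\C\to N$ such that $P\in\sI$ and $N$ is $KK^H$-contractible for all finite $H\leq\Gamma$. The assembly map for $B$ is the induced map $K_*((B\otimes P)\rtimes_r\Gamma)\to K_*(B\rtimes_r\Gamma)$.
\item[(MN4)] The algebras for which the assembly map is bijective form a localizing subcategory. It contains all algebras induced from subgroups which satisfy the conjecture with coefficients. In particular, it contains $\sI$.
\end{itemize}

\begin{definition}
Let $\sI_Z$ be the localizing subcategory of $KK^\Gamma$ generated by the algebras induced from the groups $\Gamma_S$, $S\neq\varnothing$. A morphism is a $Z$-equivalence if its cone lies in $\sI_Z$.
\end{definition}

The $Z$-equivalences are exactly the morphisms which become invertible in the Verdier quotient $KK^\Gamma/\sI_Z$. The tensor product of an induced algebra with any $\Gamma$-algebra is induced from the same subgroup, so $\sI_Z$ is a tensor ideal. If $Z$ has finite point stabilizers, then $\sI_Z=\sI$.

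Let $\cT\subseteq\cL(\ell^2\N_0)$ be the Toeplitz algebra, generated by the shift $s$, and put $e=1-ss^*$. The kernel $\cT_0$ of the character $s\mapsto1$ contains $\cK=\cK(\ell^2\N_0)$ and is KK-contractible.

\begin{lemma}\label{toeplitz}
For $A=\cT$ and for $A=\cT_0$, the map $u_A:\C\to(A,e)^{\otimes Z}$ is a $Z$-equivalence.
\end{lemma}
\begin{proof}
The algebra $D=(A,e)^{\otimes Z}$ acts faithfully on the Hilbert space with basis $\delta_m$, where $m:Z\to\N_0$ is finitely supported. Consider the ideals $D_S=A^{\otimes S}\otimes(\cK,e)^{\otimes Z\setminus S}$, and let $D_n$ be the closed sum of the $D_S$ with $|S|\leq n$. Then $D_0$ consists of the compact operators, and $u_A:\C\to D_0$ is a $KK^\Gamma$-equivalence. Put $Q=A/\cK$. Since $D_SD_{S'}\subseteq D_{S\cap S'}$ and all the algebras are nuclear,
\[
D_n/D_{n-1}\cong\bigoplus_{|S|=n}Q^{\otimes S}\otimes(\cK,e)^{\otimes Z\setminus S}\qquad(n\geq1).
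\]
This is a sum of algebras induced from the groups $\Gamma_S$, so it lies in $\sI_Z$.

We need an equivariant section. Fix a c.p.c.\ section $\sigma:Q\to A$. Let $M_S$ project onto the span of those $\delta_m$ with $m(z)>m(z')$ for all $z\in S$, $z'\notin S$. The $M_S$ with $|S|=n$ are mutually orthogonal. Hence
\[
(x_S)_S\mapsto\sum_SM_S\,(\sigma^{\otimes S}\otimes\id)(x_S)\,M_S
\]
is an equivariant c.p.c.\ map. If $k$ is a matrix unit, it sends $y\otimes k$ to $r_1^{\otimes S}\sigma^{\otimes S}(y)r_2^{\otimes S}\otimes k$, where $r_1,r_2$ are projections of finite corank. So it is a section of $D_n\to D_n/D_{n-1}$, and $D_{n-1}\to D_n$ is a $Z$-equivalence by (MN1).

Let $R_n$ project onto the span of those $\delta_m$ whose support has at most $n$ elements. For $x\in A^{\otimes S}\otimes e^{\otimes Z\setminus S}$ we have $R_nxR_n\in D_n$, and $R_nxR_n=x$ if $n\geq|S|$. By (MN2), $D$ is the homotopy colimit of the $D_n$. The functor $KK^\Gamma\to KK^\Gamma/\sI_Z$ preserves countable sums and exact triangles, so it inverts $D_0\to D$.
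\end{proof}

\section{Existence of infinite Kasparov products}\label{products}

\begin{definition}
A pointed cycle from $(A,p)$ to $(B,q)$ consists of a graded Hilbert $B$-module $E$, an even representation $\pi:A\to\cL(E)$, an odd self-adjoint operator $F$ and an even vector $\xi$ such that, with $\theta=\theta_{\xi,\xi}$,
\[
\langle\xi,\xi\rangle=q,\quad\pi(p)\xi=\xi,\quad F^2=1-\theta,\quad[F,\pi(p)]=0,\quad[F,\pi(A)]\subseteq\cK(E).
\]
\end{definition}

Note that $\theta$ is a projection and $F\theta=0$. Pointed cycles can be pulled back along pointed homomorphisms and pushed forward along pointed surjections.

Suppose $(A,p)=(B,q)$. We call the representation $\pi$ \emph{trivial} if $E=A\oplus E'$ with $A$ even and $\pi=\id\oplus0$. We call the pointed cycle trivial if, in addition, $\xi=(p,0)$.

\begin{definition}
A weight for a pointed cycle is a non-degenerate homomorphism $\rho:C_0[0,\infty)\to\cK((1-\theta)E)$ whose values are even and commute with $F$ and $\pi(p)$. Let $h_m=\rho(\min(\,\cdot\,,m))$, extended by zero on $\theta E$. The weight is adapted to a homogeneous operator $x\in\cL(E)$ if $[h_mF,x]$ converges in norm as $m\to\infty$.
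\end{definition}

The next lemma is a variant of the construction of unbounded cycles in \cite{B-J}.

\begin{lemma}\label{weights}
Given countably many homogeneous $x_i\in\cL(E)$ with $[F,x_i]$ compact, there is a weight $\rho$ adapted to all of them. If we are also given a pointed surjection $\psi:B\to B'$ and such a family for $(\psi_*E,\psi_*F)$, then we can arrange that $\psi_*\rho$ is adapted to that family.
\end{lemma}
\begin{proof}
On $(1-\theta)E$, the grading, $F$ and $2\pi(p)-1$ generate a finite group of unitaries. By averaging, we find a strictly positive contraction $k\in\cK((1-\theta)E)$ which commutes with them. Consider the operators $\theta+f(k)$, where $f\in C_c(0,1]$, $0\leq f\leq1$, and $f=1$ on a given compact set. They form a convex set containing an approximate unit of $\cK(E)$, hence also a quasicentral one. So we can inductively choose such functions $f_n$, with $f_n=1$ on $[1/n,1]$ and on the support of $f_{n-1}$, such that $v_n=\theta+f_n(k)$ satisfies
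\[
\|[v_n,x_i]\|+\|(1-v_n)[F,x_i]\|\leq2^{-n}\qquad(i\leq n).
\]
The function $\omega=\sum_n(1-f_n):(0,1]\to[0,\infty)$ is continuous and proper. Put $\rho(f)=(f\circ\omega)(k)$. Then $h_m=\sum_{n\leq m}(1-v_n)$, so $[h_mF,x_i]$ converges. For the second claim, make the same choices for $k\oplus\psi_*k$ on $E\oplus\psi_*E$.
\end{proof}

Now fix a pointed cycle and a weight. Let $\cE$ be the inductive limit of the graded exterior tensor products $E^{\otimes S}$ along $\eta\mapsto\eta\otimes\xi\otimes\dots\otimes\xi$. It is a Hilbert $(B,q)^{\otimes Z}$-module, on which $\Gamma$ acts by permutations with the usual signs. A homogeneous $x\in\cL(E)$ gives an operator $x_z$ acting in position $z$. We have $[x_z,y_{z'}]=0$ for $z\neq z'$, and $g(x_z)=x_{gz}$. Since $\pi(p)\xi=\xi$, the projections $P_S=\prod_{z\notin S}\pi(p)_z$ are well defined, and
\[
\Pi\Big(\bigotimes_{z\in S}a_z\Big)=\prod_{z\in S}\pi(a_z)_z\cdot P_S
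\]
defines an equivariant representation of $(A,p)^{\otimes Z}$.

We have $\cE=\bigoplus_S\cE_S$, where $\cE_S$ is the range of $\prod_{z\in S}(1-\theta)_z\prod_{z\notin S}\theta_z$. On $\cE_S$, the $F_z$ with $z\in S$ are anticommuting self-adjoint unitaries, and the other $F_z$ vanish. Put $Y=\bigsqcup_S[0,\infty)^S$. The maps $\rho^{\otimes S}\otimes\theta^{\otimes Z\setminus S}$ combine to an equivariant non-degenerate homomorphism
\[
\varrho:C_0(Y)\to\cK(\cE).
\]
Its values commute with all $F_z$ and all $P_S$.

Choose $\lambda:Z\to[1,\infty)$ with finite sublevel sets such that $C_g=\sup_z|\lambda(g^{-1}z)-\lambda(z)|$ is finite for every $g$. For example, take a proper length function on $\Gamma$ and orbit representatives $z_1,z_2,\dots$, and put $\lambda(z)=i+\min\{|g|:gz_i=z\}$ on $\Gamma z_i$. For $y\in[0,\infty)^S$, let
\[
w_z(y)=y_z+\lambda(z)\quad(z\in S),\qquad W(y)=\Big(\sum_{z\in S}w_z(y)^2\Big)^{1/2}.
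\]
The function $W$ is proper on $Y$. Define an odd self-adjoint operator $T$ by
\[
T=0\ \text{ on }\cE_\varnothing,\qquad T=\sum_{z\in S}\varrho(w_z/W)F_z\ \text{ on }\cE_S\quad(S\neq\varnothing).
\]

\begin{lemma}\label{T}
{$\,$}
\begin{itemize}
\item[(i)] $1-T^2$ is the projection onto $\cE_\varnothing$, which is compact.
\item[(ii)] $g(T)-T$ is compact for all $g\in\Gamma$.
\item[(iii)] If $\rho$ is adapted to $x$, then $[T,x_z]$ is compact for all $z\in Z$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) holds because the $F_z$ anticommute.

For (ii), note that $g(T)$ is the operator built from $\lambda\circ g^{-1}$. Denote the corresponding functions by $w'$ and $W'$. Then $(g(T)-T)^2=\varrho(f)$, where $f=0$ for $S=\varnothing$, and otherwise
\begin{equation}\label{est}
f=\Big\|\frac{w'}{W'}-\frac wW\Big\|_2^2\leq\frac{4\|w'-w\|_2^2}{W^2}\leq4C_g^2\,\frac{|S|}{W^2}.
\end{equation}
Let $n_R$ be the number of $z$ with $\lambda(z)\leq R$. Then $W^2\geq(|S|-n_R)R^2$, so $|S|/W^2\leq n_R/W^2+1/R^2$ for every $R>0$. Thus $f\in C_0(Y)$. A self-adjoint operator with compact square is compact.

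For (iii), write $f^0$ and $f^1$ for the even and odd parts of $f\in C_0(\mathbb R)$. The map $f\mapsto\varrho(f^0\circ W)+\varrho(f^1\circ W)T$ is a non-degenerate homomorphism into $\cK(\cE)$. It defines a regular self-adjoint operator $\cD=\varrho(W)T$ with compact resolvent and with core $\varrho(C_c(Y))\cE$. On each vector of this core, $\cD$ agrees for large $m$ with the bounded operator
\[
\cD_m=\sum_{\lambda(z')\leq m}\big((h_m+\lambda(z'))F\big)_{z'}.
\]
For $m\geq\lambda(z)$ we have $[\cD_m,x_z]=[(h_m+\lambda(z))F,x]_z$. This converges in norm to an operator $b$. For $\eta,\zeta$ in the core, it follows that $\langle\cD\zeta,x_z\eta\rangle=\langle\zeta,b\eta\pm x_z\cD\eta\rangle$. As $\cD$ is self-adjoint, $x_z$ preserves its domain and $[\cD,x_z]=b$ is bounded. By \cite{B-J} (see also \cite[\S~17.11]{Bl}), the commutator $[\cD(1+\cD^2)^{-1/2},x_z]$ is compact. Finally,
\[
T-\cD(1+\cD^2)^{-1/2}=\varrho\big(1-W(1+W^2)^{-1/2}\big)T
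\]
is compact.
\end{proof}

\begin{proposition}\label{power}
Let $x$ be a pointed cycle from $(A,p)$ to $(B,q)$, with a weight adapted to a dense subset of $\pi(A)$. Then $(\cE,\Pi,T)$ defines a class
\[
x^{\otimes Z}\in KK^\Gamma\big((A,p)^{\otimes Z},(B,q)^{\otimes Z}\big)
\]
with the following properties.
\begin{itemize}
\item[(i)] Pulling back $x$ along a pointed homomorphism $\phi$ pulls back $(\cE,\Pi,T)$ along $\phi^{\otimes Z}$. Pushing $x$ and its weight forward along a pointed surjection $\psi$ pushes $(\cE,\Pi,T)$ forward along $\psi^{\otimes Z}$.
\item[(ii)] If $x$ is trivial, then $x^{\otimes Z}$ is the identity.
\item[(iii)] $x^{\otimes Z}\circ u_A=u_B$.
\end{itemize}
\end{proposition}
We will not need to know whether $x^{\otimes Z}$ depends on the weight.
\begin{proof}
$T$ commutes with the $P_S$, so Lemma~\ref{T} shows that $(\cE,\Pi,T)$ is an equivariant Kasparov module. (i) holds by construction. In (ii), $\Pi$ is the sum of the identity representation and a zero representation. It acts by compact operators, so $T$ may be replaced by $0$.

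For (iii), $x^{\otimes Z}\circ u_A$ is represented by $T$ on $P_\varnothing\cE=\cE_\varnothing\oplus\cE'$. The first summand represents $u_B$. For $t\geq0$, let $T_t$ and $W_t$ be built from $\lambda+t$. The $T_t$ define a self-adjoint unitary on $C_0([0,\infty),\cE')$. For $S\neq\varnothing$ we have $|S|/W_t^2\leq\min(|S|/W^2,(1+t)^{-2})$. So by \eqref{est}, this unitary is invariant modulo compact operators. It is therefore a homotopy, parametrized by $[0,\infty]$, from $(\cE',T)$ to the zero module.
\end{proof}

\section{Existence of equivariant KK-equivalences}\label{equiv}

We proceed in three steps. The first turns Kasparov modules into pointed cycles. The second proves the main result for pointed homomorphisms. The third reduces the general case to the second.

\paragraph{\it First step}

Call a Kasparov module $(E,\pi,F)$ normalized if $F=F^*$ and $F^2=1$. To normalize a module, first make $F$ a self-adjoint contraction by taking its real part and using functional calculus. Then pass to
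\begin{equation}\label{double}
E\oplus E^{\rm op},\qquad\pi\oplus0,\qquad
\begin{pmatrix}F&(1-F^2)^{1/2}\\(1-F^2)^{1/2}&-F\end{pmatrix}.
\end{equation}
This commutes with pulling back and pushing forward, and it preserves triviality of representations.

\begin{lemma}\label{pointing}
Let $(A,p)$ and $(B,q)$ be pointed, and let $(E,\pi,F)$ be a normalized Kasparov $(A,B)$-module. Let $\sigma$ be a representation of $A$ on $\ell^2$ such that $\sigma(p)$ has infinite rank. Assume that one of the following holds.
\begin{itemize}
\item[(a)] $I$ is the kernel of a pointed surjection $\psi:B\to A$, $K_0(I)=0$, and $\psi_*\pi$ is trivial.
\item[(b)] $I=B$, and the class of the module sends $[p]$ to $[q]$.
\end{itemize}
Then there is a pointed cycle with module $E\oplus(\ell^2\otimes I)\oplus(\ell^2\otimes I)^{\rm op}\oplus E'$ and representation $\pi\oplus\sigma\oplus\sigma\oplus0$, whose operator is a compact perturbation of $F\oplus\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\oplus F'$, for some $E'$ and $F'$. In case (a), its push-forward along $\psi$ is a trivial pointed cycle.
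\end{lemma}
\begin{proof}
Delete the off-diagonal corners of $F$ with respect to $\pi(p)$. They are compact. So $F$ is now a self-adjoint contraction which commutes with $\pi(p)$, and $1-F^2$ is compact.

Let $X^\pm=\pi(p)E^\pm$. In case (a) we have $\psi_*X^+=pA$ and $\psi_*X^-=0$, and we choose a lift $\eta\in X^+q$ of $p$. In case (b) we put $\eta=0$. The operator
\[
V:X^+\to qB\oplus X^-,\qquad\zeta\mapsto(\langle\eta,\zeta\rangle,F\zeta)
\]
is unitary modulo compact operators. In case (a), $\psi_*V$ is the identity of $pA$. So in both cases, $V^*V-1$ and $VV^*-1$ lie in the ideals $\cK(X^+I)$ and $\cK((qB\oplus X^-)I)$.

The restriction of $V$ to $X^+I$ has an index in $K_0(I)$, and this index vanishes. In case (a) the group is zero, and in case (b) the index is the image of $[p]$ minus $[q]$. Put $L=\sigma(p)\ell^2\otimes I$, so that $L\cong L\oplus L\cong\ell^2\otimes I$. By Kasparov's stabilization theorem, the restriction of $V\oplus1_L$ defines a unitary in the corona algebra of $\cK\otimes I$ with trivial $K_1$-class. After adding the identity on further copies of $L$, which we absorb into $L$, this unitary is homotopic to $1$. It then lifts to a unitary.

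Hence there is $k\in\cK(X^+I\oplus L,(qB\oplus X^-)I\oplus L)$ such that
\[
U=(V\oplus1_L)+k:\ X^+\oplus L\to qB\oplus X^-\oplus L
\]
restricts to a unitary between the submodules over $I$. The operators $U^*U-1$ and $UU^*-1$ lie in the ideals of compact operators on these submodules, and they vanish on them. So $U$ is unitary.

Put $\xi=U^*q$. On the range of $(\pi\oplus\sigma\oplus\sigma)(p)$, use the odd self-adjoint operator given by $U$ followed by the projection onto $X^-\oplus L$. Its square is $1-\theta_{\xi,\xi}$. On the orthogonal complement, apply \eqref{double} to the restriction of $F\oplus\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. This adds the summand $E'$, and the off-diagonal entries are compact. We obtain a pointed cycle of the required form. In case (a), $\psi_*(\ell^2\otimes I)=0$ and $\psi_*\xi=p$, so the push-forward is trivial.
\end{proof}

\paragraph{\it Second step}

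\begin{proposition}\label{hom}
If a pointed homomorphism $\phi:(A,p)\to(B,q)$ is a KK-equivalence, then $\phi^{\otimes Z}$ is a $KK^\Gamma$-equivalence.
\end{proposition}
\begin{proof}
Let $(E_0,\pi_0,F_0)$ be a Kasparov $(B,A)$-module which represents the inverse of $\phi$.

We first find a right inverse. Let $C=\{(a,f)\in A\oplus C([0,1],B):f(0)=\phi(a)\}$, pointed by $(p,q)$, and let $\psi(a,f)=f(1)$. The kernel of $\psi$ is the mapping cone of $\phi$, so its K-theory vanishes. Choose a homotopy from $\phi_*E_0$ to $(B,\id,0)$, and glue it to $E_0$ at the endpoint $0$. This gives a Kasparov $(B,C)$-module. Indeed, a matching pair of compact operators is compact on the glued module: after subtracting a compact lift of its first component, it is a compact operator on the submodule over the ideal $C_0((0,1],B)$.

Normalize this module and apply Lemma~\ref{pointing}(a). We get a pointed cycle $x$ from $B$ to $C$ such that $\psi_*x$ is trivial. By Lemma~\ref{weights} and Proposition~\ref{power}, $\psi^{\otimes Z}\circ x^{\otimes Z}=\id$. Since $\psi$ is homotopic to $\phi\circ\pr_A$ through pointed homomorphisms, $\phi^{\otimes Z}$ has a right inverse.

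For a left inverse, choose a Kasparov $(A,C([0,1],A))$-module with fibre $\phi^*E_0$ at $0$ and fibre $(A,\id,0)$ at $1$, and normalize it. Let $\sigma_0$ be a representation of $B$ on $\ell^2$ such that $\sigma_0(q)$ has infinite rank. Apply Lemma~\ref{pointing}(a) with $\psi=\ev_1$ and $\sigma=\sigma_0\circ\phi$. We get a pointed cycle $y$ whose fibre at $1$ is trivial.

The fibre of $y$ at $0$ carries a representation of $B$, namely the sum of $\pi_0$, two copies of $\sigma_0$, and zero representations. By the form of the operator in Lemma~\ref{pointing}, it commutes with that representation modulo compact operators. So this fibre is $\phi^*x'$ for a pointed cycle $x'$ from $B$ to $A$. By Lemma~\ref{weights}, $y$ has a weight which is adapted to a dense subset of $A$ and whose fibre at $0$ is adapted to a dense subset of $B$. With these weights, Proposition~\ref{power} gives
\[
(x')^{\otimes Z}\circ\phi^{\otimes Z}=\ev_0^{\otimes Z}\circ y^{\otimes Z}=\ev_1^{\otimes Z}\circ y^{\otimes Z}=\id.\qedhere
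\]
\end{proof}

\paragraph{\it Third step}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group and $Z$ a countable $\Gamma$-set. Let $(A,p)$ and $(B,q)$ be separable pointed C*-algebras which admit a KK-equivalence sending $[p]$ to $[q]$. Then there is a $KK^\Gamma$-equivalence $(A,p)^{\otimes Z}\to(B,q)^{\otimes Z}$ which carries $u_A$ to $u_B$.
\end{theorem}
\begin{proof}
By Lemma~\ref{pointing}(b), the KK-equivalence is represented by a pointed cycle $(E,\pi,F,\xi)$ with $E^+$ full. Put $J=\cK(E^+)$. The tensor power of $(E^+,\xi)$ is an equivariant Morita equivalence between $(J,\theta)^{\otimes Z}$ and $(B,q)^{\otimes Z}$, and it carries $u_J$ to $u_B$. By Proposition~\ref{hom}, it suffices to find a pointed algebra $C$ with pointed homomorphisms to $(A,p)$ and to $(J,\theta)$ which are KK-equivalences.

Let $\pi_+(a)$ and $\pi_-(a)$ be the restrictions of $\pi(a)$ and $F\pi(a)F$ to $E^+$. These are representations which agree modulo $J$, and $\pi_+(p)=\pi_-(p)+\theta$. The quasihomomorphism $(\pi_+,\pi_-)$ defines an invertible class $x\in KK(A,J)$. The algebra
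\[
M=\{(a,m)\in A\oplus\cL(E^+):m-\pi_+(a)\in J\}
\]
is an extension of $A$ by $J$ with two splittings $s_\pm=(\id,\pi_\pm)$. Define $\alpha:A\to M_2(M)$ and $\beta:A\oplus J\to M_2(M)$ by
\[
\alpha(a)=\diag(s_+(a),0),\qquad\beta(a,k)=\diag(s_-(a),k).
\]
By split exactness, $\beta$ is a KK-equivalence, and $\beta^{-1}\circ\alpha=(\id,x)$ in KK. Let
\[
C=\{(a,f,c)\in A\oplus C([0,1],M_2(M))\oplus(A\oplus J):f(0)=\alpha(a),\ f(1)=\beta(c)\}.
\]
The projection $\pr_A:(a,f,c)\mapsto a$ has the c.p.c.\ section $a\mapsto(a,(1-t)\alpha(a),0)$. Its kernel is the mapping cone of $\beta$, so $\pr_A$ is a KK-equivalence. The projection $\pr_J$ onto the $J$-component of $c$ has class $x\circ\pr_A$, so it is a KK-equivalence as well. Finally, rotating $\theta$ from the first diagonal corner to the second gives a path of projections $f$ from $\alpha(p)$ to $\beta(p,\theta)$. We point $C$ by $(p,f,(p,\theta))$.
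\end{proof}

\begin{corollary}\label{cone}
For every pointed C*-algebra $(A,p)$, the map $u_A$ is a $Z$-equivalence.
\end{corollary}
\begin{proof}
The map $\cT_0\to\cT_0\otimes A$, $t\mapsto t\otimes p$, is a pointed homomorphism between KK-contractible algebras. Put $D=(\cT_0,e)^{\otimes Z}$. By Proposition~\ref{hom}, $\id_D\otimes u_A$ is invertible in $KK^\Gamma$. We have
\[
(u_{\cT_0}\otimes\id)\circ u_A=(\id_D\otimes u_A)\circ u_{\cT_0}.
\]
Both $u_{\cT_0}$ and $u_{\cT_0}\otimes\id$ are $Z$-equivalences, by Lemma~\ref{toeplitz} and because $\sI_Z$ is a tensor ideal. Hence so is $u_A$.
\end{proof}

\begin{corollary}\label{BC}
Let $\Gamma$ be a countable group, $A$ a non-zero unital separable C*-algebra, and $B$ a separable $\Gamma$-C*-algebra.
\begin{itemize}
\item[(i)] $\Gamma$ satisfies the Baum-Connes conjecture with coefficients in $B\otimes A^{\otimes\Gamma}$ if and only if it does so with coefficients in $B$.
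\item[(ii)] The unital inclusion $\C\to\cO_2^{\otimes\Gamma}$ is isomorphic to the morphism $\C\to N$ of (MN3). In particular, there is a long exact sequence \eqref{LES}.
\end{itemize}
\end{corollary}
\begin{proof}
By Corollary~\ref{cone}, the cone of $\id_B\otimes u_A$ lies in $\sI$. So (i) follows from (MN4).

For (ii), it remains to show that $\cO_2^{\otimes\Gamma}$ is $KK^H$-contractible for finite $H\leq\Gamma$. Apply Proposition~\ref{hom} to the $H$-set $H$ and the inclusion $\C\to(\C\oplus\cO_2,(1,0))$. It shows that $\bigoplus_{\varnothing\neq S\subseteq H}\cO_2^{\otimes S}$ is $KK^H$-contractible. Hence so is the summand $\cO_2^{\otimes H}$, which is an $H$-invariant tensor factor of $\cO_2^{\otimes\Gamma}$.
\end{proof}

\section{The Baum-Connes conjecture in the case of amenable actions}

By Lemma~\ref{toeplitz}, a $\Gamma$-algebra $B$ lies in $\sI_Z$ as soon as $\id_B\otimes u_\cT$ vanishes. Our aim is to deduce this vanishing from amenability. The argument uses \S~\ref{products}, but not \S~\ref{equiv}.

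Let $\Cl(Z)$ be the graded C*-algebra generated by anticommuting odd self-adjoint unitaries $c_z$, $z\in Z$, with $g(c_z)=c_{gz}$.

\begin{lemma}\label{clifford}
In $KK^\Gamma$, the map $u_\cT$ factors through the unital inclusion $\C\to\Cl(Z)$.
\end{lemma}
\begin{proof}
Let $E^+=e\cT\oplus\cT$, $E^-=\cT$ and $\xi=(e,0)$. Let $F$ vanish on $e\cT$ and exchange the two copies of $\cT$. This is a pointed cycle from $(\C,1)$ to $(\cT,e)$. Since $1_E$ is compact, $\rho(f)=f(0)(1-\theta)$ is a weight, and it is adapted to every homogeneous operator. The unitary $E^+\to E^-$, $(a,b)\mapsto a+sb$, defines an odd self-adjoint unitary $c$ on $E$. The operators $c_z$ give an equivariant representation of $\Cl(Z)$ on $\cE$. By Lemma~\ref{T}, $(\cE,T)$ is a Kasparov module for this representation. Its restriction to $\C$ represents $u_\cT$ by Proposition~\ref{power}(iii).
\end{proof}

Consider the following condition on a $\Gamma$-C*-algebra $B$.
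\begin{itemize}
\item[($*$)] For all finite $\Sigma\subseteq\Gamma$, finite $\mathcal F\subseteq B$ and $\ve>0$, there is a finite sum $G=\sum_zb_z\otimes c_z\in B\otimes\Cl(Z)$ with $b_z=b_z^*$ and $\|G\|\leq2$, such that $\|g(G)-G\|$, $\|[G,b]\|$ and $\|(G^2-1)b\|$ are at most $\ve$ for $g\in\Sigma$ and $b\in\mathcal F$.
\end{itemize}

\begin{proposition}\label{vanish}
If $B$ satisfies ($*$), then $B\in\sI_Z$.
\end{proposition}
\begin{proof}
Let $Z'$ be the disjoint union of two copies of $Z$. Then $\sI_{Z'}=\sI_Z$. Choose $G_1,G_2,\dots$ as in ($*$), lying alternately over the two copies, with $\Sigma$ exhausting $\Gamma$, $\mathcal F$ exhausting a dense subset of $B$, and $\ve\to0$. The Clifford generators in $G_{n+1}$ anticommute with those in $G_n$. So by including the coefficients of $G_n$ in the next set $\mathcal F$, we can arrange that $\|G_nG_{n+1}+G_{n+1}G_n\|\leq1/n$. Put
\[
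G_{n+t}=\cos(\pi t/2)\,G_n+\sin(\pi t/2)\,G_{n+1}\qquad(0\leq t\leq1).
\]
This is a bounded continuous path of odd self-adjoint elements. Along it, $g(G_t)-G_t$, $[G_t,b]$ and $(G_t^2-1)b$ tend to zero. So $(C_0([1,\infty),B\otimes\Cl(Z')),G)$ is a homotopy, parametrized by $[1,\infty]$, from the inclusion $B\to B\otimes\Cl(Z')$ to zero.

By Lemma~\ref{clifford} for $Z'$, we get $\id_B\otimes u_\cT=0$. Hence the suspension of $B$ is a direct summand of the cone of this map. That cone lies in $\sI_{Z'}$ by Lemma~\ref{toeplitz}, and localizing subcategories are closed under summands.
\end{proof}

Let $\mathfrak Z$ be the centre of $B^{**}$. Following Anantharaman-Delaroche \cite{AD}, the action on $B$ is \emph{amenable} if there is an equivariant conditional expectation $\ell^\infty(\Gamma)\bar\otimes\mathfrak Z\to\mathfrak Z$. See \cite{B-E-W,O-S} for equivalent definitions. The first half of the next proof is a Hahn-Banach argument of the kind used in \cite{O-S}. The second half uses the familiar fact that averages of many commuting copies of a family almost commute.

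\begin{lemma}\label{star}
If $\Gamma$ is exact and acts amenably on $B$, then $B$ satisfies ($*$) for $Z=\Gamma$.
\end{lemma}
\begin{proof}
Fix $\Sigma\ni1$ and $\ve>0$. For a finitely supported family $m=(m_z)_{z\in\Gamma}$ in a $\Gamma$-algebra, write $(\partial_gm)_z=g(m_{g^{-1}z})-m_z$. By exactness \cite[Theorem~5.1.7]{B-O}, there are a finite set $S$ and positive $\nu_z\in\ell^\infty(\Gamma)$, zero for $z\notin S$, with $\sum_z\nu_z=1$ and $\sum_z|(\partial_g\nu)_z|\leq\ve$ for $g\in\Sigma$. Amenability gives an equivariant unital positive map $\ell^\infty(\Gamma)\to\mathfrak Z$. The image $\bar\nu$ of $\nu$ satisfies
\[
\Big\|\sum_zt_z(\partial_g\bar\nu)_z\Big\|\leq\ve\qquad(g\in\Sigma,\ t\in\{\pm1\}^{\Sigma S}).
\]

Let $\mathcal C$ be the convex set of families $m$ in $B_+$ which are supported in $S$ and satisfy $\sum_zm_z\leq1$. Kaplansky's density theorem, applied to the column $(\bar\nu_z^{1/2})_z$, shows that $\bar\nu$ is a weak* limit of elements of $\mathcal C$. Also, each sum above is a weak* limit of elements $r_{g,t}\in B$ of norm at most $\ve$. So for finite $\mathcal F\subseteq B$, the convex set of tuples
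\[
\Big([m_z,b],\ \big(1-\textstyle\sum_zm_z\big)b,\ \sum_zt_z(\partial_gm)_z-r_{g,t}\Big)_{z\in S,\,b\in\mathcal F,\,g,\,t}
\]
has $0$ in its weak closure, hence in its norm closure. Thus for every $\delta>0$, there is $m\in\mathcal C$ with
\begin{equation}\label{convex}
\|[m_z,b]\|\leq\delta,\qquad\Big\|\Big(1-\sum_zm_z\Big)b\Big\|\leq\delta,\qquad\Big\|\sum_zt_z(\partial_gm)_z\Big\|\leq2\ve
\end{equation}
for all $z$, $b$, $g$ and $t$ as above. The point is that $S$ does not depend on $\mathcal F$ or $\delta$.

Choose such families $m^1,\dots,m^k$ one after another, enlarging $\mathcal F$ each time, so that $\|[g(m^i_z),g'(m^j_{z'})]\|\leq\delta$ for $i\neq j$ and $g,g'\in\Sigma$. Their average $m$ still satisfies \eqref{convex}, and in addition $\|[g(m_z),g'(m_{z'})]\|\leq\delta+2/k$.

Let $k\to\infty$ and $\delta\to0$, and let $\mathcal F$ exhaust a dense subset of $B$. We obtain positive elements $m_z$, $z\in S$, of $\ell^\infty(\N,B)/c_0(\N,B)$ which commute with $B$. Their sum is a contraction acting as the identity on $B$, and the $g(m_z)$, $g\in\Sigma$, commute with each other. By commutativity, the last inequality of \eqref{convex} now says that $\sum_z|(\partial_gm)_z|\leq2\ve$. So $G=\sum_zm_z^{1/2}\otimes c_z$ satisfies $G^2=\sum_zm_z$ and
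\[
(g(G)-G)^2=\sum_z\big(g(m_{g^{-1}z})^{1/2}-m_z^{1/2}\big)^2\leq\sum_z|(\partial_gm)_z|\leq2\ve.
\]
Only the finite-dimensional algebra $\Cl(\Sigma S)$ is involved. Hence late terms of a sequence representing $G$ verify ($*$), with $2\sqrt\ve$ in place of $\ve$.
\end{proof}

\begin{theorem}\label{amenable}
Let $\Gamma$ be a countable group.
\begin{itemize}
\item[(i)] If $\Gamma$ is exact and acts amenably on a separable C*-algebra $B$, then $B\in\sI$. In particular, the assembly map $K_*^{\rm top}(\Gamma;B)\to K_*(B\rtimes_r\Gamma)$ is an isomorphism.
\item[(ii)] If a countable $\Gamma$-set $Z$ carries an invariant mean, then $\sI_Z=KK^\Gamma$. In particular, if all $\Gamma_S$, $S\neq\varnothing$, satisfy the Baum-Connes conjecture with coefficients, then so does $\Gamma$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) follows from Lemma~\ref{star}, Proposition~\ref{vanish} and (MN4). In (ii), there are almost invariant, finitely supported, real unit vectors $\zeta\in\ell^2(Z)$. The elements $G=\sum_z\zeta(z)c_z$ satisfy $G^2=1$ and $\|g(G)-G\|=\|g\zeta-\zeta\|$. So $\C$ satisfies ($*$) and lies in the tensor ideal $\sI_Z$. Now use (MN4).
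\end{proof}

\begin{corollary}
Let $\Gamma$ be exact and torsionfree. Then any two amenable, pointwise outer actions of $\Gamma$ on $\cO_2$ are cocycle conjugate.
\end{corollary}
\begin{proof}
Such an action lies in $\sI$, and it is contractible over the only finite subgroup. So it is $KK^\Gamma$-contractible, because $KK^\Gamma(X,\cO_2)=0$ for all $X\in\sI$ by Frobenius reciprocity. By Gabe and Szab\'o \cite{G-S}, two amenable pointwise outer actions on unital Kirchberg algebras are cocycle conjugate if there is a $KK^\Gamma$-equivalence between them which preserves the $K_0$-class of the unit.
\end{proof}

\section{Examples}

We return to the map \eqref{CEL}. We first treat full shifts and their noncommutative analogues, and then a system for which the map is not surjective.

\subsection{Full shifts and wreath products}

The following formula was obtained in \cite{C-E-K-N} for reduced crossed products, assuming the Baum-Connes conjecture with coefficients.

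\begin{corollary}\label{formula}
Let $A$ be unital, and suppose there is a KK-equivalence $\C\oplus J\to A$ which sends $[(1,0)]$ to $[1]$. Then for every countable group $\Gamma$ and countable $\Gamma$-set $Z$, the algebra $A^{\otimes Z}$ is $KK^\Gamma$-equivalent to $\bigoplus_SJ^{\otimes S}$, where $J^{\otimes\varnothing}=\C$. Consequently,
\[
K_*(A^{\otimes Z}\rtimes\Gamma)\cong\bigoplus_{[S]}K_*(J^{\otimes S}\rtimes\Gamma_S)
\]
for both full and reduced crossed products. The sum runs over the orbits of finite subsets of $Z$.
\end{corollary}
\begin{proof}
We have $(\C\oplus J,(1,0))^{\otimes Z}=\bigoplus_SJ^{\otimes S}$. Apply Theorem~\ref{main}, descent, and Green's imprimitivity theorem.
\end{proof}

\begin{example}
The full shift $\{0,\dots,n\}^Z$ has an invariant regular basis consisting of the cylinder sets which prescribe only non-zero symbols. Here $A=\C^{n+1}$ and $J=\C^n$, and the equivalence is given by the pointed homomorphism $\C\oplus J\to M_2(A)$, $(t,j)\mapsto\diag(t,j)$. Its tensor power induces \eqref{CEL}. So by Proposition~\ref{hom}, the map \eqref{CEL} is bijective for all full shifts. For a non-trivial torsionfree group $\Gamma$, we get
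\[
K_0(C^*(\mathbb Z/2\wr\Gamma))\cong K_0(C^*(\Gamma))\oplus\bigoplus_\N\mathbb Z,\qquad K_1(C^*(\mathbb Z/2\wr\Gamma))\cong K_1(C^*(\Gamma)),
\]
for full and for reduced group C*-algebras. Taking $J=0$ in Corollary~\ref{formula}, we also see that $\cO_\infty^{\otimes Z}$ is always $KK^\Gamma$-equivalent to $\C$.
\end{example}

\begin{corollary}
Let $H$ be a countable a-T-menable group and $\Gamma$ any countable group. Then $H\wr\Gamma$ satisfies the Baum-Connes conjecture (with trivial coefficients) if and only if $\Gamma$ does.
\end{corollary}
\begin{proof}
The preimages in $H\wr\Gamma$ of the finite subgroups of $\Gamma$ are a-T-menable, so they satisfy the conjecture \cite{H-K}. By \cite[Theorem~2.1]{C-E-O}, it follows that $H\wr\Gamma$ satisfies the conjecture if and only if $\Gamma$ does so with coefficients in $C^*_r(H)^{\otimes\Gamma}$. Now apply Corollary~\ref{BC}(i).
\end{proof}

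For instance, this applies to cocompact lattices $\Gamma$ in $SL_3(\mathbb R)$, for which Lafforgue \cite{La} proved the conjecture with trivial coefficients.

\subsection{An invariant regular basis for which the formula fails}

We adapt the ghost projections of \cite{H-L-S}. Take an expander sequence of $d$-regular graphs, $d\geq3$, whose girths tend to infinity and whose diameters are bounded by a constant times their girths. After passing to a subsequence, Osajda \cite{Os} constructs a finitely generated graphical small cancellation group $\Gamma$ whose Cayley graph contains isometric copies of these graphs. Let $X_n\subseteq\Gamma$ be their vertex sets. By the small cancellation condition, the label of a cycle in one of the graphs cannot be read along any other path in these graphs. Hence every cycle of the Cayley graph lies in at most one of the sets $gX_n$.

Let $\mathcal M$ consist of the sets $gX_n$ and their non-empty intersections. Each member is either some $gX_n$ or spans a forest of degree at most $d$. Let $\Omega$ be the closure of $\mathcal M$ in $\{0,1\}^\Gamma$ with the empty set removed. For $f\in\mathcal M$, put $V_f=\{\omega\in\Omega:f\subseteq\omega\}$.

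\begin{proposition}\label{counter}
The sets $V_f$ form an invariant regular basis for $\Omega$, and the map \eqref{CEL} is not surjective.
\end{proposition}
\begin{proof}
Let $f_0\subseteq\Gamma$ be finite and non-empty. The compact open set $\{\omega:f_0\subseteq\omega\}$ is either empty or equal to $V_f$, where $f$ is the smallest member of $\mathcal M$ containing $f_0$. Indeed, this holds on the dense subset $\mathcal M$. So the $V_f$ are closed under non-empty intersections and generate the compact open sets. The point $f\in V_f$ lies in no smaller $V_{f'}$. This proves the first claim.

Let $U=\{\omega:1\in\omega\}$ and $\Delta=\sum_g1_Uu_g1_U\in C_0(\Omega)\rtimes_r\Gamma$, where $g$ runs over the generators and their inverses. The regular representations at the points $f\in\mathcal M$ form a faithful family. At $f$, the element $\Delta$ acts as the adjacency operator of the graph spanned by $f$, extended by zero. For a forest, this operator has norm at most $2\sqrt{d-1}<d$. For $X_n$, it has the eigenvalue $d$, with a spectral gap which is uniform in $n$. So $d$ is isolated in the spectrum of $\Delta$. Its spectral projection $p$ vanishes at the forests and is non-zero at every $X_n$.

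The orbit of $f\in\mathcal M$ is closed and discrete in $\Omega$, and $\Gamma_f$ is finite. Restriction to this orbit gives a map
\[
r_f:K_0(C_0(\Omega)\rtimes_r\Gamma)\to K_0(C^*(\Gamma_f)).
\]
We have $r_f[p]=0$ if $f$ is a forest, and $r_{X_n}[p]\neq0$ for all $n$. The component $\iota_f$ of \eqref{CEL} is induced by $u_g\mapsto1_{V_f}u_g$, $g\in\Gamma_f$. So $r_f\iota_f=\id$, and $r_f\iota_{f'}=0$ unless $f$ contains a translate of $f'$.

Suppose that $[p]=\sum_f\iota_f(x_f)$, a finite sum over orbit representatives. If $x_f\neq0$ for some forest $f$, choose such an $f$ with fewest vertices. Then $0=r_f[p]=x_f$, a contradiction. So only finitely many of the $X_n$ contribute. For large $m$, the set $X_m$ contains no translate of any of them. Hence $r_{X_m}[p]=0$, which is again a contradiction.
\end{proof}

\begin{question}
The group in Proposition~\ref{counter} is not exact. Is \eqref{CEL} bijective for all exact groups? For which shifts of finite type does it come from a $KK^\Gamma$-equivalence, whatever the group? Can exactness be dropped from Theorem~\ref{amenable}(i)? Is there a direct way to compute the K-theory of $\cO_2^{\otimes\Gamma}\rtimes_r\Gamma$ for $\Gamma=SL_3(\mathbb Z)$?
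\end{question}

\end{document}
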